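\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathrm{CC}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dec}{dec}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\bad}{bad}

\title[The communication cost of correlated equilibria]
{The communication cost of approximate correlated equilibria in two-player games}
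\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two players with $N$ actions each, who know only their own payoffs, exchange messages in order to find an $\varepsilon$-correlated equilibrium. We show that at accuracy $\varepsilon=N^{-\gamma}$ the number of bits they need is $N^{\min\{2,\,1+2\gamma\}+o(1)}$, for every $\gamma>0$. Up to subpolynomial factors, swap regret minimization is thus an optimal protocol down to $\varepsilon=N^{-1/2}$, and from there on nothing is better than sending a payoff matrix.
\end{abstract}

\maketitle

\section{Introduction}

Taking up a question of Babichenko and Rubinstein \cite{BR}, we determine how much two players have to communicate in order to find an approximate correlated equilibrium, when the accuracy is polynomially small in the number $N$ of their actions.

\emph{Correlated equilibria} (CE, for short) go back to Aumann \cite{Aumann}. They are the distributions of recommended actions under which nobody gains by replacing the recommendation with a function of it. Someone who knows all the payoffs can compute one by linear programming. Players who know only their own payoffs can approach one by adaptive play, see \cite{HMC,BM}. With the algorithm of Blum and Mansour \cite{BM}, the empirical distribution of play is an $\varepsilon$-CE after $O(N\varepsilon^{-2}\log N)$ periods.

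\emph{Communication complexity} measures the best that any such procedure can achieve, as observed by Conitzer and Sandholm \cite{CS} and by Hart and Mansour \cite{HM}. The players are allowed to cooperate fully, so lower bounds for learning against an adversary do not apply. For Nash equilibria, the cost is essentially known. Babichenko and Rubinstein \cite{BR} proved a polynomial lower bound at constant accuracy, which G\"o\"os and Rubinstein \cite{GR} later raised to $N^{2-o(1)}$. The survey \cite{Bab} gives a broad account of the subject.

The corresponding problem for CE was posed in \cite{BR}. Ganor and Karthik \cite{GK} showed that $\Omega(N)$ bits are needed at accuracy of order $N^{-3}$. Ko and Schvartzman \cite{KS} obtained the bound $\Omega(\varepsilon^{-1/2}\log N)$ for $\varepsilon=\Omega(1/N)$. In the other direction, Peng and Rubinstein \cite{PR1} and Dagan, Daskalakis, Fishelson and Golowich \cite{DDFG} found protocols of polylogarithmic cost for constant $\varepsilon$. Their cost is exponential in $1/\varepsilon$, however. At polynomially small accuracy, the best upper bound has remained $\min\{N^2,N\varepsilon^{-2}\}$, up to logarithms.

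Here, we prove that this upper bound is the right one. Our results are the following.
\begin{itemize}
\item[-] For every $\delta>0$ and every $\varepsilon\le N^{-\delta}$, finding an $\varepsilon$-CE takes at least $N^{1-\delta}\min\{N,\varepsilon^{-2}\}$ bits when $N$ is large, even with public randomness.
\item[-] If the players observe only each other's actions, then for $N^{-1/2}\le\varepsilon\le N^{-\delta}$ no uncoupled dynamics reaches an $\varepsilon$-CE polynomially faster than that of \cite{BM}.
\item[-] As a tool, we show how linear constraints on a player's conditional beliefs can be imposed in all approximate CE, with a loss in accuracy that does not depend on the number of constraints.
\end{itemize}

Every game has an $\varepsilon$-CE with a short description, namely a rounded Nash equilibrium. The lower bound therefore comes from a dichotomy. Our game asks the players to solve a hard fixed point problem, and a mediator can evade this task at the price of a little correlation. Each evasion is recorded in the actions of both players, and the task is then posed again. Either the problem is eventually solved, or the players come to share one of almost $N$ possible records. In the second case, the equilibrium discloses almost $\min\{N,\varepsilon^{-2}\}$ private bits of one player for each record.

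Several ingredients have precedents. Repeating a hard game in order to exhaust a limited supply of correlation is due to Foster, Golowich and Kakade \cite{FGK}, see also \cite{PR2}. Chen, Daskalakis, Farina, Golowich and Platanos \cite{CDFGP} recently brought this method to normal-form games, using audit actions to enforce linear constraints. They prove conditional computational hardness for mixtures of $N^{o(1)}$ product distributions. Our constraints resemble those for correlation plans in \cite{vSF}. Imitation games for fixed points come from \cite{MT}, and their use together with a lifting theorem comes from \cite{BR}. The idea of splitting an address between the actions of the two players is taken from \cite{GR}.

Section~\ref{SectPrelim} fixes the notation and recalls the results that we quote. In Section~\ref{SectRoles} we introduce an auxiliary class of games, which we put in normal form in Section~\ref{SectNormal}. The hard game is built and analyzed in Section~\ref{SectHard}. The main theorem is stated and proved in Section~\ref{SectMain}. Section~\ref{SectToy} illustrates the evasion mentioned above, and Appendix~\ref{SectApp} contains some facts on hashing.

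\section{Preliminaries and notation}\label{SectPrelim}

Logarithms are to base $2$, and $\avg$ denotes a uniform average over a finite set. A game between Alice and Bob is a pair $U^A,U^B\colon[N]\times[N]\to[0,1]$. A distribution $\mu$ on $[N]\times[N]$ is an \emph{$\varepsilon$-CE} if
\[
\sum_{a,b}\mu(a,b)\big(U^A(\theta(a),b)-U^A(a,b)\big)\le\varepsilon
\qquad\text{for all }\theta\colon[N]\to[N],
\]
and likewise for Bob. In the communication problem, Alice knows $U^A$ and Bob knows $U^B$. They use public coins and exchange bits. At the end, Bob writes down a distribution, free of charge, which has to be an $\varepsilon$-CE with probability at least $2/3$. The least worst-case number of bits exchanged is denoted by $\CC(N,\varepsilon)$. Duplicating actions shows that it is non-decreasing in $N$.

Let $\Gamma=\{0,\dots,\ell-1\}^d$, with the maximum distance. A \emph{Brouwer function} is a map $F\colon\Gamma\to\{0,\pm e_1,\dots,\pm e_d\}$ such that $p+F(p)\in\Gamma$ for all $p$, and no two points at distance $1$ carry opposite unit vectors. Every Brouwer function has a zero, see \cite[Section 2.1]{CT}.

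\begin{theorem}[\cite{CT}]\label{ThmCT}
For each $d\ge2$ there is $c_d>0$ such that, for large $\ell$, any randomized algorithm that finds a zero of a Brouwer function makes at least $c_d\ell^{d-1}$ queries in expectation on some input.
\end{theorem}

For a partial Boolean function $g$, let $\mathsf R(g)$ be its bounded-error randomized query complexity. A \emph{sabotaged input} is a string over $\{0,1,*\}$ that can be completed both to a $0$-input and to a $1$-input. Let $\mathsf{RS}(g)$ be the worst-case expected number of queries needed to find a $*$ in such a string.

\begin{theorem}[\cite{BK}]\label{ThmBK}
For all partial Boolean functions $g,g'$, one has $\mathsf R(g)\ge\mathsf{RS}(g)/3$ and $\mathsf{RS}(g\circ g')\ge\mathsf{RS}(g)\,\mathsf{RS}(g')$.
\end{theorem}

\begin{theorem}[\cite{CFKMP}]\label{ThmLift}
There is a constant $c$ with the following property. Let $g$ be a partial Boolean function of $M$ bits. Suppose that each input bit is the inner product modulo $2$ of a string held by Alice and a string held by Bob, both of length $\lceil c\log M\rceil$. Then computing $g$ with bounded error takes $\Omega(\mathsf R(g))-O(1)$ bits of communication.
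\end{theorem}

A family of linear maps $H\colon\mathbb F_2^L\to\mathbb F_2^{L'}$ is \emph{$(K,\chi)$-lossless} if $\avg_H|H(S)|\ge(1-\chi)|S|$ for every set $S$ with $|S|\le K$. The properties of such families that we need are collected in Lemma~\ref{LemHash}.

\begin{theorem}[{\cite{GUV}, \cite[Corollary 2.23]{Che}}]\label{ThmGUV}
Let $\alpha\in(0,1]$ and set $D=(CL\log(2K)/\chi)^{1+1/\alpha}$, with $C$ a suitable absolute constant. There is a $(K,\chi)$-lossless family of at most $D$ maps with $2^{L'}\le D\,(2K)^{1+\alpha}$.
\end{theorem}

\section{The game with roles}\label{SectRoles}

We first describe games in which each player acts in many roles. What a player knows in one role is a function of what she knew and did in the preceding one.

\begin{definition}\label{DefRoles}
A \emph{game with roles} consists of the following objects.
\begin{itemize}
\item[\textbf{i)}] A rooted tree of $T$ \emph{roles}. Each role $t$ has finite sets $C_t$ of \emph{contexts} and $D_t$ of \emph{choices}, and the action set $A_t=C_t\times D_t$. The sets $C_t$ are disjoint, and the root has a single context. We write $c(a)$ for the context of an action $a$.
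\item[\textbf{ii)}] For each role $t$ with parent $t^-$, a map $\varphi_t\colon A_{t^-}\to C_t$.
\item[\textbf{iii)}] For each such $t$, a family $\mathcal S_t$ of subsets of $C_t$, called \emph{tests}, which contains $C_t$ and all singletons.
\item[\textbf{iv)}] Payoffs $u^A_{t,t'},u^B_{t,t'}\colon A_t\times A_{t'}\to[-T,T]$, for Alice in role $t$ and Bob in role $t'$.
\end{itemize}
The payoffs are private, and everything else is public.
\end{definition}

\begin{definition}\label{DefSol}
A \emph{$\xi$-solution} is a family of non-negative measures $\mu_{t,t'}$ on $A_t\times A_{t'}$, with total masses in $[1-\xi,1+\xi]$, such that the following conditions hold, together with their counterparts for Bob.
\begin{itemize}
\item[\textbf{(Opt)}] For each role $t$ and each $\theta\colon A_t\to A_t$ that preserves contexts,
\[
\sum_{t'}\sum_{a,b}\mu_{t,t'}(a,b)\big(u^A_{t,t'}(\theta(a),b)-u^A_{t,t'}(a,b)\big)\le\xi .
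\]
\item[\textbf{(Con)}] For each role $t$ and each role $t'$ with parent $t'^-$,
\[
\sum_{a\in A_t}\max_{S\in\mathcal S_{t'}}
\big|\mu_{t,t'}(a,\,c(b)\in S)-\mu_{t,t'^-}(a,\,\varphi_{t'}(b)\in S)\big|\le\xi .
\]
\end{itemize}
\end{definition}

We use probabilistic language for each $\mu_{t,t'}$. There need not be a joint law for more than two roles, so we have to say how different pairs of roles are compared.

\begin{remark}\label{RemMove}
Fix a role for Alice. Suppose that each of her actions singles out at most $L$ contexts of Bob's role $t'$. On these pairs, the law of (her action, his context) differs by at most $L\xi$ in $\ell^1$ from the law obtained by applying $\varphi_{t'}$ in the parent role. This is \textbf{(Con)} for singletons. We refer to it as \emph{moving} Bob along an edge of the tree, in either direction. Alice is moved in the same way.
\end{remark}

Most of our payoffs have one form. Let $E$ be an event and $V$ a value, both determined by a player's context in role $t$ and the opponent's action in role $t'$. We say that $t$ \emph{reads $V$ from $t'$ on $E$} if the only payoff in role $t$ is $\one\{E,\ \text{own choice}=V\}$, earned against $t'$. A role may also read \emph{on average} over several triples $(V,t',E)$, with the payoffs averaged accordingly.

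\begin{lemma}\label{LemRead}
Let $v$ be any function from the contexts of a reading role to its choices. Then
\[
\avg\PP(E,\ \text{choice}\ne v)\le2\avg\PP(E,\ V\ne v)+\xi .
\]
The same holds on each class of a partition of the contexts, with errors that sum to at most $\xi$.
\end{lemma}

\begin{proof}
Apply \textbf{(Opt)} to the deviation that chooses $v$. It gives $\avg\PP(E,\text{choice}\ne V)\le\avg\PP(E,v\ne V)+\xi$, and the claim follows by the triangle inequality. For a partition, deviate only on the classes where this is profitable.
\end{proof}

\section{The game in normal form}\label{SectNormal}

We now turn a game with roles into an ordinary game. At the same time, we give Alice a private sign $R(c,i)\in\{-1,1\}$ for each context $c$ and each $i\in[r]$. Every equilibrium will disclose certain averages of these signs.

\begin{proposition}\label{PropNormal}
Let $\kappa\in(0,1)$ and $\varepsilon\le\kappa^3$, and let $r\le\kappa^6\varepsilon^{-2}$ be a power of two. There is a game with payoffs in $[0,1]$ and $O\big(Tr+\sum_t(|A_t|+|\mathcal S_t|)\big)$ actions, in which Alice's payoffs are determined by $(u^A,R)$ and Bob's by $u^B$, with the following property. Every $\varepsilon$-CE determines, by a public rule, a $\xi$-solution with $\xi=O(T^6\kappa)$ and numbers $Y_t(a,i)$ such that, for every role $t$,
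\begin{equation}\label{EqRev}
\sum_{a\in A_t}\sum_{i=1}^r\Big|Y_t(a,i)-\sum_{b\in A_t}\mu_{t,t}(a,b)R(c(b),i)\Big|\le\xi r .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the game.}
In Bob's copy of the tree, attach to every role a new leaf, its \emph{probe}, with contexts $[r]\times\{-1,1\}$ and a single choice. The \emph{ordinary actions} of a player are the actions of all roles in that player's tree.

Let $n_t$ be the size of the subtree rooted at $t$. To an action $b$ in role $t$ we associate a distribution $P_b$ on contexts. For each child $t'$ other than the probe, it puts mass $n_{t'}/n_t$ on $\varphi_{t'}(b)$. If $t$ has a probe, it spreads mass $1/n_t$ uniformly over the contexts $(i,R(c(b),i))$, $i\in[r]$, of the probe. The remaining mass goes to the root context. The distributions $P_a$ for Alice are defined in the same way, without probes.

The other actions are \emph{audits}. An audit is a function $g$ on the opponent's contexts. Both players have the audits $\pm\varepsilon\kappa^{-3}\one_S$, for all tests $S$. Alice has further audits for each probe. These are $\pm\varepsilon\kappa^{-3}$ times the indicator of its contexts, and the functions $g(i,z)=\pm h_iz$ on its contexts, where $h$ runs over the rows of an $r\times r$ Hadamard matrix. All audits vanish at the root context. When an action is itself an audit, we let its context be the root context and its distribution $P$ be the point mass there.

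Put $D_g(b)=g(c(b))-\langle g,P_b\rangle$. Alice's payoff is
\[
U^A(a,b)=\one\{a\text{ is an audit }g\}\big(D_g(b)-\varepsilon\kappa^{-2}\big)
-\one\{b\text{ is an audit }g'\}\,g'(c(a))+\varepsilon\kappa^{-1}v^A(a,b),
\]
and Bob's is defined symmetrically. To define $v^A$, let $w_t$ and $w'_t$ be the probability vectors proportional to $n_t$ in Alice's and in Bob's tree. Their entries are at least $1/(4T^2)$. On $A_t\times A_{t'}$ we set $v^A=u^A_{t,t'}/(16T^5w_tw'_{t'})$, and we set $v^A=0$ if a probe or an audit is involved. Thus $|v^A|\le1$, and payoffs lie in $[-5,5]$. After rescaling them to $[0,1]$, an $\varepsilon$-CE $\mu$ has regrets at most $10\varepsilon$ in the present units.

\emph{Step 2: audits are rare.}
For an action $b$ of Bob, let $G_b=\sum_g\mu(g,b)\,g$, summed over Alice's audits. Bob can replace $b$ by an ordinary action whose context minimizes $G_b$. Hence
\[
\EE\,U^B\ge-\sum_b\min G_b-O(\varepsilon/\kappa).
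\]
The same holds for Alice, with functions $G_a$. In $U^A+U^B$, the terms $g(c(b))$ and $g'(c(a))$ cancel. If $p$ is the sum of the two probabilities of auditing, we get
\[
\EE\,(U^A+U^B)\le-\sum_b\langle G_b,P_b\rangle-\sum_a\langle G_a,P_a\rangle-\varepsilon\kappa^{-2}p+O(\varepsilon/\kappa).
\]
Since $\langle G,P\rangle\ge\min G$ for every distribution $P$, it follows that $p=O(\kappa)$.

\emph{Step 3: the constraints.}
For an ordinary action $a$, let $e(a)=\max_g\sum_b\mu(a,b)D_g(b)\ge0$. Alice can replace each such $a$ by a maximizing audit. She then gains $\sum_ae(a)$. She pays a fee of at most $\varepsilon\kappa^{-2}$, and forgoes at most $\varepsilon\kappa^{-3}p+\varepsilon\kappa^{-1}$. Therefore
\begin{equation}\label{EqDefect}
\sum_ae(a)=O(\varepsilon\kappa^{-2}).
\end{equation}
The same holds for Bob's ordinary actions outside the probes, because at their contexts all of Alice's audits are bounded by $\varepsilon\kappa^{-3}$.

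Dividing \eqref{EqDefect} by $\varepsilon\kappa^{-3}$, we see that the tests are satisfied with total error $O(\kappa)$. In particular, given $a$, the mass of Bob's role $t'$ is $n_{t'}/n_{t'^-}$ times that of its parent, up to this error. As audits are rare, Bob's role has law $w'$ given Alice's action, with total error $O(T^2\kappa)$. Likewise, Alice's role has law $w$ given any of Bob's actions outside the probes. So $\mu(A_t\times A_{t'})=w_tw'_{t'}+O(T^2\kappa)$.

Let $\mu_{t,t'}$ be the restriction of $\mu$ to $A_t\times A_{t'}$, divided by $w_tw'_{t'}$. The condition on total masses and \textbf{(Con)} follow. A deviation that preserves contexts changes only the last term of the deviator's payoff, which gives \textbf{(Opt)}.

Finally, fix $t$ and $a\in A_t$. With $(i,z)$ ranging over the probe of $t$, put
\[
Z_a(i)=r\sum_{z}z\,\mu(a,(i,z))-\frac1{n_t}\sum_{b\in A_t}\mu(a,b)R(c(b),i).
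\]
Then $|\langle h,Z_a\rangle|\le r\,e(a)$ for every Hadamard row $h$. By orthogonality, $\|Z_a\|_2\le r\,e(a)$. Hence \eqref{EqDefect} yields $\sum_a\|Z_a\|_1=O(r^{3/2}\varepsilon\kappa^{-2})=O(\kappa r)$. Multiplying by $n_t/(w_tw'_t)$, we obtain \eqref{EqRev}, where $Y_t(a,i)$ is the corresponding multiple of the first term of $Z_a(i)$.
\end{proof}

\section{The hard game}\label{SectHard}

Fix $\delta\in(0,1/10)$ and let $n$ be a large power of two. In expressions such as $n^{O(\delta)}$ and $O(1/\delta)$, the implied constants are absolute. Other constants, and all $o(\cdot)$ terms, may depend on $\delta$. We set
\[
d=\lceil1/\delta\rceil,\quad
\ell=2^{\lceil(\log n)^{1/3}\rceil},\quad
k=2\Big\lfloor\frac{\log n}{d\log\ell}\Big\rfloor,\quad
s=\lceil(\log n)^{1/4}\rceil,\quad
\zeta=n^{-\delta^3}.
\]

\subsection{The nested fixed point problem}

Let $\Sigma=\{\pm e_1,\dots,\pm e_d,\mathrm{stop}_0,\mathrm{stop}_1\}$. We encode a Brouwer function $F$ and a bit $v$ by a binary string indexed by $\Gamma\times\Sigma$. Its entry at $(p,\pm e_i)$ says whether $F(p)=\pm e_i$. Its entry at $(p,\mathrm{stop}_c)$ is $1$ exactly when $c=v$ and $p$ lies within distance $1$ of a zero of $F$. Let $f$ be the partial function that maps this string to $v$, and let $f_k$ be the $k$-fold composition of $f$ with itself.

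The inputs of $f_k$ are indexed by $(\Gamma\times\Sigma)^k$. We split them between the players as in Theorem~\ref{ThmLift}, using strings of length $O(\log n)$. Fix an input in the domain of $f_k$. Each \emph{address} $\alpha\in(\Gamma\times\Sigma)^j$, $0\le j\le k$, has a value $\val(\alpha)$. For $j=k$ this is an input bit. For $j<k$, the bits $\val(\alpha,p,\tau)$ encode a Brouwer function $F_\alpha$ and the bit $\val(\alpha)$. The task is to compute $\val(\emptyset)$.

\begin{lemma}\label{LemHard}
This task requires $n^{2-2\delta-o(1)}$ bits of communication.
\end{lemma}

\begin{proof}
Given $F$, put a $*$ in both stop entries of every point within distance $1$ of a zero. This is a sabotaged input of $f$. Each entry is determined by $3^d$ values of $F$, and a $*$ locates a zero. Thus $\mathsf{RS}(f)\ge3^{-d}c_d\ell^{d-1}$ by Theorem~\ref{ThmCT}. Since $\ell^{dk}=n^{2-o(1)}$ and $k=o(\log n)$, Theorem~\ref{ThmBK} gives $\mathsf R(f_k)\ge n^{2-2/d-o(1)}$. Now apply Theorem~\ref{ThmLift}.
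\end{proof}

\subsection{The definition of the game}\label{SectDef}

Set
\[
c_0=\frac1{8(d+1)},\qquad K=\lfloor(1-c_0)^{-s}\rfloor,\qquad
\beta=\frac{11}{\log K},\qquad J=\lceil2\beta\log n\rceil .
\]
Thus $k$ has order $(\log n)^{2/3}$ and $J$ has order $(\log n)^{3/4}$. Theorem~\ref{ThmGUV} provides three families on strings of length $4\log n$, to which shorter strings are padded.
\begin{itemize}
\item[-] \emph{Long hashes} $H$ are $(2n,\zeta)$-lossless, with $\alpha=\delta$. There are at most $n^{2\delta^2}$ of them, with output length $L_0\le(1+2\delta)\log n$.
\item[-] \emph{Tags} $G$ are $(2,\zeta)$-lossless, with $\alpha=1$. Their number and the size of their range are $n^{O(\delta^3)}$.
\item[-] \emph{Short hashes} $E$ are $(K,2^{-12})$-lossless, with $\alpha=1$. There are $(\log n)^{O(1)}$ of them, with output length $2\log K+O(\log\log n)$.
\end{itemize}

The roles are grouped into \emph{nodes}, which themselves form a tree. A node $\omega$ has a \emph{depth} $|\omega|\le k$, a list of $|\omega|$ symbols from $\Sigma$, a \emph{budget} between $0$ and $J$, and \emph{labels}, which are binary strings of a fixed length. A label will stand for $|\omega|$ points of $\Gamma$, and hence, together with the symbols, for an address. The root node has depth $0$, budget $J$ and the empty label.

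The top role of a node is its \emph{entry}, whose context is the label and which has a single choice. Among the children of the entry are an \emph{answer role}, which chooses a bit, and $|\omega|$ \emph{recall roles}, each of which chooses a point of $\Gamma$. Their context is again the label. Payoffs that we do not specify are zero. Except in item \textbf{i)} of the search nodes below, the rules are the same for both players.

A node whose labels are longer than $L_0+\delta\log n$ is a \emph{compression node}. Otherwise, it is a \emph{lookup node} if its depth is $k$. The remaining nodes are \emph{search nodes} if their budget is positive, and \emph{dead nodes} if it is zero. A dead node has no further roles.

\subsubsection*{Compression nodes}
There is one child node for each long hash $H$. It has label $H\lambda$, where $\lambda$ is the label at the entry, and the same depth, symbols and budget. The answer role reads, on average over $H$, the opponent's answer at the child $H$, on the event that the opponent's label there is $H\lambda$.

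\subsubsection*{Search nodes}
We use the scales
\[
\Delta=\frac1{8d\ell},\qquad\Delta_0=\frac{\Delta}{2sd},\qquad
\varrho_j=\ell^{-2(s+1-j)},\qquad\eta_j=\zeta\varrho_1^{3(s+1-j)}\qquad(1\le j\le s),
\]
and a power of two $h\in[\eta_1/(2\ell),\eta_1/\ell]$. A \emph{shift} is a multiple $\varsigma\in[0,1)$ of $s^{-3}$. We put $q_\varsigma(y)=\lfloor y/\Delta_0+\varsigma\rfloor$, coordinatewise. For $q\in\mathbb Z^d$, let $\pi(q)\in\Gamma$ have the coordinates $\lfloor\Delta_0q_i/(2\Delta)+\ell/2\rfloor$, truncated to $[0,\ell-1]$.

A point of $\mathbb R^{sd}$ is \emph{$\varsigma$-safe} if all its coordinates are at distance more than $3\varrho_s$ from the jumps of $q_\varsigma$. Since $6\varrho_s<\Delta_0s^{-3}$, each point is unsafe for at most a fraction $d/s^2$ of the shifts.

\begin{itemize}
\item[\textbf{i)}] \emph{Rounds.} A path of $s$ roles starts from the entry. The $j$-th has context $(\lambda,\bar x^1,\dots,\bar x^{j-1})$ and chooses $x^j\in[-1,1]^d\cap h\mathbb Z^d$. Here $\bar x^j$ is a nearest point to $x^j$ in $\varrho_j\mathbb Z^d$. The path is followed by an \emph{end role} with context $(\lambda,\bar x)$, where $\bar x=(\bar x^1,\dots,\bar x^s)$. For Bob we write $y$ in place of $x$.

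When both players are in round $j$ with the same $\lambda$, each of them receives
\[
-\tfrac12\sum_{i=1}^d\big(|x^j_i-y^j_i|-\varrho_j\big)_+^2 ,
\]
and Bob also receives $-\eta_j\|y^j\|_2^2/2$. In addition, Bob plays round $j$ against Alice's answer role at each call $(\varsigma,j,\pm e_i)$, defined next. There he receives $\pm\eta_js^{-3}y^j_i$ if her label begins with his $\lambda$ and her answer is $1$.

\item[\textbf{ii)}] \emph{Calls.} For each shift $\varsigma$, each $j\le s$ and each $\tau\in\Sigma$, a child node follows the end role. It has label $(\lambda,q_\varsigma(\bar x^j))$, depth $|\omega|+1$, the additional symbol $\tau$, and the same budget.

\item[\textbf{iii)}] \emph{Verdicts.} For each $\varsigma$, a child of the end role keeps the context $(\lambda,\bar x)$ and chooses $v\in\{0,1,*\}$. A verdict $v\in\{0,1\}$ earns $1$ against the answer role of each call $(\varsigma,j,\mathrm{stop}_v)$, if the opponent has label $(\lambda,q_\varsigma(\bar x^j))$ and answers $1$. The verdict $*$ earns $1/2$ against the end role, if the opponent has the same $\lambda$ and the same $q_\varsigma(\bar x)$.

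\item[\textbf{iv)}] \emph{Continuations.} For each $\varsigma$ and each short hash $E$, a child node follows the verdict role. It has label $(\lambda,Eq_\varsigma(\bar x),v)$, the same depth and symbols, and a budget smaller by one.

\item[\textbf{v)}] \emph{Reports.} For each $(\varsigma,E)$, another child of the verdict role has context $(\lambda,\bar x,v)$. It reads the opponent's answer at the continuation $(\varsigma,E)$, on the event that the opponent's label there is $(\lambda,Eq_\varsigma(\bar x),v)$. The \emph{report} is $v$ if $v\ne*$, and is the chosen bit otherwise.

\item[\textbf{vi)}] \emph{Answer.} The answer role reads the opponent's report, on average over $(\varsigma,E)$, on the event that the opponent has the same $\lambda$ and is $\varsigma$-safe.
\end{itemize}

\subsubsection*{Recall roles}
At a child of a node $\omega$, for $j\le|\omega|$, the $j$-th recall role reads the opponent's choice in the $j$-th recall role of $\omega$. If $\omega$ is a search node, it does so on the event that its own label begins with the opponent's. If $\omega$ is a compression node, the event is that its own label is the hash of the opponent's. At a call with label $(\lambda,q)$, the one new recall role reads $\pi(q)$ from the entry of the call, on the event of equal labels.

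\subsubsection*{Lookup nodes}
An address has about $2\log n$ bits, so it does not fit in a context. It will be recovered from the contexts of both players together. We regard $(\lambda,p_1,\dots,p_k)$, with $p_j\in\Gamma$, as a vector over $\mathbb F_2$. We cut $\lambda$ and the players' input strings into $O(1/\delta)$ \emph{pieces} of at most $\delta\log n$ bits.

For each pair $(H,G)$, a \emph{main path} of roles starts from the entry and then splits into two branches. Its first context is $(G\lambda,H(\lambda,0,\dots,0))$, and the tag $G\lambda$ is kept throughout. To \emph{toggle} a choice means to write it in its slot of the zero vector, apply $H$, and add the result to the current hash value. All reading takes place on the event that the two tags agree. The tag of an entry, recall or answer role is understood to be $G\lambda$.
\begin{itemize}
\item[\textbf{i)}] The main path reads $p_1,\dots,p_k$ from the recall roles, and then the pieces of $\lambda$ from the entry. It toggles each of them in turn. Its intended final value is $H(0,p_1,\dots,p_k)$.
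\item[\textbf{ii)}] The first branch reads and toggles $p_j$ again, for all $j>k/2$. Its intended final value is $H(0,p_1,\dots,p_{k/2},0,\dots,0)$.
\item[\textbf{iii)}] The second branch keeps the final value $w$ of the main path, together with a parity bit that starts at $0$. It has two roles for each piece of an input string. The first reads from the last role of the opponent's first branch, whose hash value we call $w'$. The value to be read is that piece of the player's own string, at the address given by the symbols of the node and by the solution of
\[
H(0,p_1,\dots,p_{k/2},0,\dots,0)=w',\qquad H(0,0,\dots,0,p_{k/2+1},\dots,p_k)=w+w'.
\]
It is $0$ if there is no unique solution. The second role reads the opponent's choice in the first. The inner product of the two chosen pieces is then added to the parity.
\item[\textbf{iv)}] The answer role reads the opponent's final parity, on average over $(H,G)$.
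\end{itemize}
In each role of a lookup node, and for each relevant $G$, we include among the tests the sets of contexts with a given tag.

\begin{remark}\label{RemSize}
A path in the tree of nodes contains at most $k$ calls and $J$ continuations. Together they append at most $(46+o(1))\log n$ bits to the labels. Hence the path contains $O(1/\delta)$ compression nodes. A search node has $(\log n)^{O(1)}$ children, and $(k+J)\log\log n=o(\log n)$. It follows that $T=n^{O(\delta)}$, and that there are $n^{1+O(\delta)}$ actions and tests. A player's payoffs depend only on that player's input strings.
\end{remark}

\subsection{The value revealed by a solution}

Given a solution, let $m_\omega(\lambda)$ be the probability that both labels equal $\lambda$ when both players are at the entry of $\omega$. The following condition says that the players do not share too many labels.
\begin{itemize}
\item[\textbf{(R)}] At every node $\omega$, the labels with $m_\omega(\lambda)\le1/n$ have total $m_\omega$-mass at most $\zeta$.
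\end{itemize}

\begin{proposition}\label{PropValue}
Consider a $\xi$-solution with $\xi\le n^{-2\delta}$ that satisfies \textbf{\emph{(R)}}. Then Alice's answer at the root node equals $\val(\emptyset)$ with probability $1-o(1)$.
\end{proposition}

\begin{proof}
The errors in \textbf{(Opt)} and \textbf{(Con)} will only be multiplied by factors of at most $n^{2\delta^3+o(1)}$. We omit them from the notation. Thus each relation below holds up to an additive error, and these errors, summed over the labels of a node, are at most $n^{-\delta}$. We call a quantity \emph{small} if it is at most $n^{o(1)}\sqrt\zeta$, uniformly over the nodes.

In each role of a search node, and in the entry, answer and recall roles of its children, only $n^{o(1)}$ contexts begin with a given label. On the event of equal labels, we may therefore move the players freely among these roles, by Remark~\ref{RemMove}. The same goes for the entry, answer and recall roles of any single node.

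We assign addresses to labels from the top down. A call label $(\lambda,q)$ extends the address of $\lambda$ by $\pi(q)$ and the new symbol. A continuation label has the address of $\lambda$. At the child $H$ of a compression node $\omega$, a label $\lambda'$ has the address of $\dec_H(\lambda')$. This is a preimage of $\lambda'$ with the largest value of $m_\omega$, or any label if there is no preimage. We write $\val(\lambda)$ for the value of the address of $\lambda$.

For either player, consider the probability that both labels at $\omega$ equal $\lambda$ and this player's answer differs from $\val(\lambda)$. Let $\err_\omega(\lambda)$ be the larger of the two. Note that $\err_\omega\le m_\omega$.

\subsubsection*{Step 1: compression and recall}
Let $\omega$ be a compression node. Call a pair of labels $(\lambda,\tilde\lambda)$ \emph{impure} for $H$ if $H\lambda=H\tilde\lambda$, but it is not the case that $\lambda=\tilde\lambda=\dec_H(H\lambda)$. Let $I_H$ be the probability of an impure pair, summed over all pairs of roles of $\omega$. The laws involved do not depend on $H$, and at most $2n$ labels have $m_\omega(\lambda)>1/n$. So \textbf{(R)} and parts a) and b) of Lemma~\ref{LemHash} give $\avg_HI_H=O(k^2\zeta)$.

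Call $H$ \emph{good} if $I_H\le\sqrt\zeta$. All but a small fraction of the hashes are good. A node is \emph{regular} if the path leading to it uses a good hash at every compression node.

Let $g_\omega$ be the largest probability, over players and recall roles of $\omega$, that the labels are equal and the recalled point is not the one in the address. We claim that
\begin{equation}\label{EqRecall}
g_\omega\text{ is small at every regular node.}
\end{equation}
At a child of a search node $\omega$, Lemma~\ref{LemRead} gives the bound $2g_\omega$.

Now consider Alice at the child $H$ of a compression node $\omega$, with label $\lambda'$. Moving her back to $\omega$, we see that the reading event occurs with a wrong value supplied with probability at most $g_\omega+I_H$. By Lemma~\ref{LemRead}, she errs on the reading event with probability at most $2(g_\omega+I_H)$. Next take the event that she errs and that Bob's label at the child is also $\lambda'$, and move Bob back to the entry of $\omega$. Outside probability $I_H$, his label there is $\dec_H(\lambda')$. On this part he can be moved on to the recall role, where the reading event holds. The bound at the child is thus $2g_\omega+3I_H$. As the tree of nodes has height $o(\log n)$, we obtain \eqref{EqRecall}.

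We also record the effect of a compression node $\omega$ on answers. Let $W_H(\lambda)$ be the probability that Alice has label $\lambda$ in her answer role, while Bob has label $H\lambda$ at the child $H$ and answers $1-\val(\lambda)$ there. Given Alice's action, the reading event is at least as likely as equality of the labels at $\omega$, for every $H$. By Lemma~\ref{LemRead}, her error at $\lambda$ is at most $2\avg_HW_H(\lambda)$.

The labels with $\dec_H(H\lambda)\ne\lambda$ contribute at most $I_H$ to $\sum_\lambda W_H(\lambda)$, as we see by moving Bob back to $\omega$. The other labels have distinct hashes. For them, moving the players between $\omega$ and its child $\omega_H$ gives
\begin{equation}\label{EqCompress}
W_H(\lambda)\le\err_{\omega_H}(H\lambda),\qquad
\sum_\lambda\big(m_{\omega_H}(H\lambda)-m_\omega(\lambda)\big)_+\le I_H .
\end{equation}
The same holds with the players exchanged.

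\subsubsection*{Step 2: lookup nodes}
We show that $\sum_\lambda\err_\omega(\lambda)$ is small at a regular lookup node $\omega$.

Fix $(H,G)$. Each label $\lambda$ has a \emph{correct run}, in which the players choose the points of its address, its pieces, and the pieces of the input strings at its address. Let $c_t(\lambda)$ be the context of this run in role $t$. The vector that is hashed in $c_t(\lambda)$ does not depend on $(H,G)$. We apply Lemma~\ref{LemHash}~b) to its law in each role, after discarding the labels with $m_\omega(\lambda)\le1/n$. Together with \textbf{(R)}, parts a) and c) of that lemma and Markov's inequality, this shows that all but a small fraction of the pairs $(H,G)$ have the following properties.
\begin{itemize}
\item[-] At the entries, the tags agree and the labels differ with probability at most $\sqrt\zeta$.
\item[-] There is a set $\Lambda$ of labels, which misses $m_\omega$-mass at most $\sqrt\zeta$, such that in each role $H$ is injective on the vectors of the correct runs from $\Lambda$.
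\item[-] $H$ is injective on the two subspaces that carry the two halves of an address. Each of them has at most $n$ elements.
\end{itemize}

Fix such a pair. For $\lambda\in\Lambda$, the context $c_t(\lambda)$ determines the correct run from $t$ onwards, for both players. A context in the second branch determines it in both branches.

By the tests on tags, the probability that a player takes a given action and the tags agree does not depend on the opponent's role. In particular, for any two roles, the tags agree with probability at most $m_\omega(\Lambda)+2\sqrt\zeta$.

Let $\bad(t)$ be the probability that the tags agree and a player in role $t$ makes an incorrect choice in a context $c_t(\lambda)$ with $\lambda\in\Lambda$. We take the larger value over the two players. It is small for the recall roles, by \eqref{EqRecall}. Next, consider the image of $m_\omega|_\Lambda$ under $\lambda\mapsto(c_t(\lambda),c_{t'}(\lambda))$. Let $\loss(t,t')$ be the total amount by which it exceeds the law of the two contexts under $\mu_{t,t'}$. The loss is zero at the entries.

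Suppose that $t^+$ is a child of $t$ and that $c_{t'}(\lambda)$ determines $c_{t^+}(\lambda)$ on $\Lambda$. We discard Alice's incorrect choices and move her, with one context for each action of Bob. This gives
\begin{equation}\label{EqLoss}
\loss(t^+,t')\le\loss(t,t')+\bad(t),
\end{equation}
and there is a symmetric inequality for Bob.

Every pair $(t,t')$ of a reading role and its source is reached from the entries by such steps. If one of the two is an entry, recall or answer role, we put that player there first and then advance the other. Otherwise the reader is in the second branch. We then advance the players alternately along the main path, next the reader along the second branch, and finally the opponent. Hence $\loss(t,t')$ is at most the sum of $\bad$ over the roles preceding $t$ and $t'$ on their paths.

The value supplied to the reader is correct whenever the two contexts, and the source's choice, belong to the same correct run. So the tags agree and an incorrect value is supplied with probability at most $\loss(t,t')+\bad(t')+2\sqrt\zeta$. By Lemma~\ref{LemRead}, $\bad(t)$ is at most twice this amount.

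We apply this along the main path, the first branch and the second branch, in that order. There are $O(k)$ roles, so the bounds grow by a factor $2^{O(k)}=n^{o(1)}$ and remain small. In the end, the value supplied to the answer role is incorrect only with small probability. We average over $(H,G)$ and use Lemma~\ref{LemRead} once more.

\subsubsection*{Step 3: search nodes}
Fix a search node $\omega$ and a label $\lambda$. In this step, all probabilities are restricted to the event that both players have this $\lambda$. Put $m=m_\omega(\lambda)$. Let $F$ be the Brouwer function at the address of $\lambda$, and let $\nu$ be the law of Bob's $\bar y$, which has mass $m$. The errors of the calls are measured by
\[
\Phi_\varsigma=\sum_{j,\tau,q}\err_{(\varsigma,j,\tau)}(\lambda,q),\qquad\Phi=\avg_\varsigma\Phi_\varsigma .
\]
We say that the players are \emph{far} if $\|\bar x^j-\bar y^j\|_\infty>3\varrho_j$ for some $j$. A \emph{$\varsigma$-cell} is a level set of $q_\varsigma$ in $\mathbb R^{sd}$. It is \emph{stopping} if one of its $s$ points $\pi(q_\varsigma(y^j))$ lies within distance $1$ of a zero of $F$. It is \emph{heavy} if its $\nu$-mass exceeds $m/K$.

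\begin{claim}\label{ClaimSpread}
The players are far with probability at most $\zeta m$. For every $\varsigma$, the heavy $\varsigma$-cells that are not stopping have total $\nu$-mass at most $o(m)+4\Phi$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{ClaimSpread}]
Fix a round $j$ and a coordinate $i$, and drop them from $x,y,\varrho,\eta$. Put
\[
\psi=\operatorname{sign}(y-x)\,(|y-x|-\varrho)_+ .
\]
For an action $a$ of Alice, the derivative of her expected payoff with respect to $x$ is $\partial(a)=\EE[\psi;a]$. For an action $b$ of Bob, of probability $m_b$, the corresponding derivative is
\[
\partial(b)=-\EE[\psi;b]+\eta\,(V(b)-y\,m_b).
\]
Here $V(b)$ is the expectation, on $b$, of Alice's answer at the call $(\varsigma,j,e_i)$ minus that at $(\varsigma,j,-e_i)$, averaged over $\varsigma$. Since $|V(b)|\le m_b$, neither derivative points outwards at $\pm1$. The second derivatives are bounded by twice the probability of the action. Deviating by one step $h$ in the direction of the derivative, we get from \textbf{(Opt)} that
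\begin{equation}\label{EqFOC}
\sum_a|\partial(a)|+\sum_b|\partial(b)|\le2hm .
\end{equation}
We multiply $\partial(a)$ by $x$ and $\partial(b)$ by $y$, and add. This yields $\EE[\psi\cdot(y-x)]\le2\eta m$, whence
\begin{equation}\label{EqVirial}
\EE|\psi|\le2\eta m/\varrho,\qquad\PP(|y-x|>2\varrho)\le\eta m/\varrho^2 .
\end{equation}
Summing the second bound over $i$ and $j$ proves the first assertion. If the players are not far and Bob is $\varsigma$-safe, then they are in the same $\varsigma$-cell. Consequently,
\begin{equation}\label{EqCells}
\avg_\varsigma\PP\big(q_\varsigma(\bar x)\ne q_\varsigma(\bar y)\big)\le(\zeta+d/s^2)\,m=o(m/s).
\end{equation}

Now partition $\mathbb R^{sd}$ into cubes of side $\Delta$, with a uniformly random translation. A \emph{past} for round $j$ is a class $Q$ of the induced partition of the first $j-1$ rounds. We sum the derivatives of both players over the actions with past $Q$, and use \eqref{EqFOC}:
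\[
\eta_j\sum_Q\Big|\sum_{b\text{ with past }Q}\big(V(b)-y\,m_b\big)\Big|
\le2hm+2\,\EE\big[|\psi|;\ \text{the two pasts differ}\big].
\]
The last term vanishes for $j=1$. For $j>1$, we average it over the translation and apply \eqref{EqVirial} to all rounds up to $j$. The result is at most
\[
\frac{4\eta_jm}{\varrho_j}\cdot\frac{3sd\varrho_{j-1}}{\Delta}
+\frac{4sd\,\eta_{j-1}m}{\varrho_1^2}=o(\eta_jm/s).
\]

Next we move Bob to his end role. Alice's answer at a call is the correct entry for the point $\pi(q_\varsigma(\bar y^j))$, unless the cells differ or the call errs. Put $\bar F(y)=\avg_\varsigma F(\pi(q_\varsigma(y)))$. We use \eqref{EqCells} and $\|y^j-\bar y^j\|_\infty\le\varrho_j$, and sum over $i$ and $j$. On average over the translation, we obtain
\begin{equation}\label{EqDrift}
\sum_{j}\sum_Q\Big\|\int_Q\big(\bar F(\bar y^j)-\bar y^j\big)\,d\nu\Big\|_1\le o(m)+\Phi .
\end{equation}

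Let $Q'\subset\mathbb R^d$ be a cube of side $\Delta$. Its \emph{grid points} are the points $\pi(q_\varsigma(y))$, for $y\in Q'$ and any $\varsigma$. They are within distance $1$ of each other, because $\Delta+2\Delta_0\le2\Delta$. Suppose that none of them is a zero of $F$. We choose $z\in\{-1,1\}^d$ as follows. If $Q'$ meets $\{y_i>1/(4d)\}$, then $y_i>0$ on $Q'$, and all its grid points have $i$-th coordinate $\ell-1$. There $F\ne e_i$, and we take $z_i=-1$. If $Q'$ meets $\{y_i<-1/(4d)\}$, we take $z_i=1$. Otherwise, we let $z_i$ be the only sign with which $e_i$ occurs at the grid points, or any sign if it does not occur. Then
\[
\langle z,\bar F(y)-y\rangle\ge1-\tfrac14\qquad\text{for }y\in Q'.
\]

Call a past $Q$ for round $j$ \emph{exceptional} if more than a fraction $1-c_0$ of its mass has $\bar y^j$ in one cube $Q'$ of the partition with no zero among its grid points. The inner product above is at least $-(1+d)$ on all of $[-1,1]^d$. So the term of such a $Q$ in \eqref{EqDrift} is at least
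\[
\big(\tfrac34(1-c_0)-c_0(1+d)\big)\nu(Q)\ge\nu(Q)/2 .
\]
On average over the translation, the points with an exceptional past in some round therefore have $\nu$-mass at most $o(m)+2\Phi$.

Finally, take a point of a $\varsigma$-cell that is not stopping. None of its $s$ cubes has a zero among its grid points. If the point has no exceptional past, then its cube in $\mathbb R^{sd}$ has mass at most $(1-c_0)^sm\le m/K$. A given cell lies inside a single cube with probability at least $1-sd\Delta_0/\Delta=1/2$. When this happens to a heavy cell that is not stopping, all its points have an exceptional past. This proves the second assertion.
\end{proof}

The \emph{correct verdict} is $\val(\lambda)$ in a stopping cell, and $*$ otherwise. Suppose for a moment that all calls were answered correctly. For an action with an incorrect verdict, switching to the correct one would then gain at least half the probability that this action is taken and the two cells agree. Wrong answers change the total payoff of any rule by at most $\Phi_\varsigma$. Hence, for either player,
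\begin{equation}\label{EqVerdict}
\PP\big(q_\varsigma(\bar x)=q_\varsigma(\bar y),\ \text{the verdict is incorrect}\big)\le4\Phi_\varsigma .
\end{equation}

Suppose that Bob is $\varsigma$-safe. Outside probability $\zeta m+8\Phi_\varsigma$, the cells agree and both verdicts are correct, so the continuation labels agree. His report can then be wrong only if $v=*$ and he chooses the wrong bit. By Lemma~\ref{LemRead}, this has probability at most $2\sum_z\err_{(\varsigma,E)}(\lambda,z,*)$. We apply the same lemma to Alice's answer role, recalling that Bob is always safe for at least $2/3$ of the shifts. The argument is symmetric in the players, and gives
\begin{equation}\label{EqSearch}
\err_\omega(\lambda)\le3\zeta m+24\Phi+6\avg_{\varsigma,E}\sum_z\err_{(\varsigma,E)}(\lambda,z,*).
\end{equation}

Let $\nu_{\varsigma,E}(z)$ be the $\nu$-mass of the $\varsigma$-cells that are neither heavy nor stopping and that $E$ maps to $z$. Bob can reach the label $(\lambda,z,*)$ only from such a cell, from a heavy cell that is not stopping, or through an incorrect verdict. By Claim~\ref{ClaimSpread}, \eqref{EqCells} and \eqref{EqVerdict}, we can write
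\begin{equation}\label{EqSplit}
m_{(\varsigma,E)}(\lambda,z,*)\le\nu_{\varsigma,E}(z)+\nu'(z)+\nu''(z).
\end{equation}
Here $\nu',\nu''\in[0,m]$ depend on $(\varsigma,E)$, with $\avg\sum_z\nu'(z)=o(m)$ and $\avg\sum_z\nu''(z)\le8\Phi$. Since $K^{-\beta}=2^{-11}$, Lemma~\ref{LemHash}~d) yields
\begin{equation}\label{EqRenyi}
\avg_{\varsigma,E}\sum_z\big(\nu_{\varsigma,E}(z)^{1+\beta}+\nu'(z)^{1+\beta}\big)\le\big(2^{-10}+o(1)\big)m^{1+\beta}.
\end{equation}

\subsubsection*{Step 4: conclusion}
Put $P=2^{10}s(d+1)$. For a node $\omega$ with budget $J_\omega$, let
\[
C_\omega=n^\beta P^{k-|\omega|}2^{-J_\omega},
\]
multiplied by $2$ if $\omega$ is a compression node. All these numbers are at most $n^{o(1)}$. Define the \emph{excess}
\[
X_\omega=\sum_\lambda\big(\err_\omega(\lambda)-C_\omega m_\omega(\lambda)^{1+\beta}\big)_+ .
\]
We show that, at every regular node,
\begin{equation}\label{EqInd}
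X_\omega\le O(s)\max\{X_{\omega'}:\omega'\text{ a regular child of }\omega\}+\text{a small term}.
\end{equation}

At a lookup node, this is Step 2. At a dead node, $C_\omega m_\omega(\lambda)^{1+\beta}\ge m_\omega(\lambda)$ whenever $m_\omega(\lambda)>1/n$, so $X_\omega\le\zeta$ by \textbf{(R)}. At a compression node, we use \eqref{EqCompress} and the fact that $x\mapsto C_\omega x^{1+\beta}$ is $n^{o(1)}$-Lipschitz on $[0,2]$. The hashes that are not good contribute a small term.

Let $\omega$ be a search node. A call has constant at most $2C_\omega/P$, and its masses $m(\lambda,q)$ sum to at most $m$. Apart from the excesses of the calls, we thus have
\[
\Phi\le s(2d+2)\cdot2C_\omega m^{1+\beta}/P=2^{-8}C_\omega m^{1+\beta}.
\]
A continuation has constant $C\le4C_\omega$. Distinguishing whether or not $x''\ge x+x'$, one checks that
\[
\min\{y,Cy^{1+\beta}\}\le2x''+16C\big(x^{1+\beta}+x'^{\,1+\beta}\big)
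\qquad\text{if }0\le y\le x+x'+x''\text{ and }x,x',x''\ge0.
\]
We combine this with \eqref{EqSearch}, \eqref{EqSplit} and \eqref{EqRenyi}. Apart from $3\zeta m$ and the excesses of the children,
\[
\err_\omega(\lambda)\le120\,\Phi+384\big(2^{-10}+o(1)\big)C_\omega m^{1+\beta}
\le\Big(\frac{15}{32}+\frac38+o(1)\Big)C_\omega m^{1+\beta}\le C_\omega m^{1+\beta}.
\]
The excesses enter with total weight $O(s)$. This proves \eqref{EqInd}.

The tree of nodes has height $O(k+J)$, and $(k+J)\log s=o(\log n)$. Hence the excess of the root is small. The constant of the root is $n^\beta P^k2^{-J}\le P^kn^{-\beta}$, which tends to $0$ because $k\log P=o(\beta\log n)$. The root has a single label, so its error is $o(1)$.
\end{proof}

\section{The cost of approximate correlated equilibria}\label{SectMain}

We can now state and prove our main result.

\begin{theorem}\label{ThmMain}
For all $N\ge2$ and $\varepsilon\in(0,1/2)$,
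\begin{equation}\label{EqUpper}
\CC(N,\varepsilon)=O\big(\min\{N^2\log(1/\varepsilon),\ N\varepsilon^{-2}\log^2N\}\big).
\end{equation}
For every $\delta_0>0$, all sufficiently large $N$ and all $0<\varepsilon\le N^{-\delta_0}$,
\begin{equation}\label{EqLower}
\CC(N,\varepsilon)\ge N^{1-\delta_0}\min\{N,\varepsilon^{-2}\}.
\end{equation}
In particular, $\CC(N,N^{-\gamma})=N^{\min\{2,\,1+2\gamma\}+o(1)}$ for every fixed $\gamma>0$.
\end{theorem}

\begin{remark}
Suppose that each player knows her own payoffs and observes the actions of the other. If the empirical distribution of $M$ periods is an $\varepsilon$-CE with probability $2/3$ in every game, then announcing the actions is a protocol of cost $2M\lceil\log N\rceil$. For $\varepsilon=N^{-\gamma}$ with $0<\gamma\le1/2$, we conclude that $M\ge N^{1-o(1)}\varepsilon^{-2}$.

As in \cite{GK}, the output of a protocol is the distribution itself. The theorem makes no claim about protocols that only draw one sample from an equilibrium.
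\end{remark}

\begin{proof}[Proof of \eqref{EqUpper}]
Both bounds are known. For the first, Alice sends her payoffs to within $\varepsilon/2$, and Bob computes an exact CE of the rounded game. For the second, both players run the algorithm of \cite{BM} for $M$ periods and announce their sampled actions. The swap regret of their mixed strategies is $O(\sqrt{MN\log N})$. By Azuma's inequality and a union bound over the $N^N$ deviations, the sampled actions obey the same bound with probability at least $2/3$. So $M=O(N\varepsilon^{-2}\log N)$ periods suffice.
\end{proof}

\begin{proof}[Proof of \eqref{EqLower}]
Fix $\delta\in(0,1/10)$ and consider the game of Section~\ref{SectDef}. Let $\kappa=n^{-C_1\delta}$ and $\varepsilon\le\kappa^3$, and let $r$ be the largest power of two not exceeding $\min\{n,\kappa^6\varepsilon^{-2}\}$. By Remark~\ref{RemSize}, we can choose the absolute constant $C_1$ so that the game of Proposition~\ref{PropNormal} has at most $n^{1+C_1\delta}$ actions, and $\xi\le n^{-2\delta}$. Given $N$, let $n$ be the largest power of two with $n^{1+C_1\delta}\le N$.

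\begin{claim}\label{ClaimSigns}
Fix measures $\mu_{t,t'}$ of mass at most $2$ that violate \textbf{\emph{(R)}}, and fix numbers $Y_t(a,i)$. If the signs $R$ are independent and uniform, then \eqref{EqRev} holds for all $t$ with probability at most $\exp(-2^{-18}rn\zeta^5)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{ClaimSigns}]
Let $t$ be the entry of a node at which \textbf{(R)} fails. Write $M=\mu_{t,t}$, a matrix indexed by labels, and let $M_\lambda$ be its row sums. At most $n\zeta/2$ rows have $M_\lambda>4/(n\zeta)$. Their diagonal entries not exceeding $1/n$ add up to at most $\zeta/2$. Hence the other rows carry diagonal mass at least $\zeta/2$.

Keep each of these other rows independently with probability $\zeta/8$. Taking expectations, we find a set $S$ of them with
\[
\sum_{\lambda\in S}M(\lambda,\lambda)-\sum_{\lambda\ne\lambda'\in S}M(\lambda,\lambda')
\ge\frac\zeta8\cdot\frac\zeta2-2\Big(\frac\zeta8\Big)^2=\frac{\zeta^2}{32}.
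\]
We may truncate $Y_t(\lambda,i)$ to $[-M_\lambda,M_\lambda]$, since this does not increase the left side of \eqref{EqRev}. We condition on the signs outside $S$ and put
\[
Y'(\lambda,i)=Y_t(\lambda,i)-\sum_{\lambda'\notin S}M(\lambda,\lambda')R(\lambda',i).
\]
If \eqref{EqRev} holds, then
\[
\sum_{\lambda\in S}\sum_iY'(\lambda,i)R(\lambda,i)\ge r\big(\zeta^2/32-\xi\big)\ge r\zeta^2/64 .
\]
On the other hand, $|Y'(\lambda,i)|\le2M_\lambda$, so the squares of these coefficients add up to at most $32r/(n\zeta)$. Hoeffding's inequality gives the claim.
\end{proof}

Take a protocol of cost $\mathfrak c=\CC(N,\varepsilon)$, and suppose that $\mathfrak c\le rn^{1-\delta}$. Given an instance of the problem in Lemma~\ref{LemHard}, Alice draws $R$ privately and the players run the protocol on the resulting game. From the output, Bob computes the measures $\mu_{t,t'}$ and the numbers $Y_t$. He then returns the more likely value of Alice's answer at the root.

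Once Bob's input and the public coins are fixed, the output takes at most $2^{\mathfrak c+1}$ values, and this list of values does not depend on $R$. Every $\varepsilon$-CE satisfies \eqref{EqRev}. By Claim~\ref{ClaimSigns} and a union bound, the output is an $\varepsilon$-CE violating \textbf{(R)} with probability at most
\[
2^{\mathfrak c+1}\exp(-2^{-18}rn\zeta^5)=o(1).
\]
By Proposition~\ref{PropValue}, Bob therefore returns $\val(\emptyset)$ with probability at least $2/3-o(1)$. Lemma~\ref{LemHard} now shows that $\mathfrak c\ge n^{2-3\delta}$.

In either case,
\[
\CC(N,\varepsilon)\ge\min\{rn^{1-\delta},n^{2-3\delta}\}\ge N^{1-O(\delta)}\min\{N,\varepsilon^{-2}\},
\]
for all $\varepsilon\le N^{-3C_1\delta}$. It remains to take $\delta$ small in terms of $\delta_0$.
\end{proof}

\section{A toy example}\label{SectToy}

The following example shows why a single imitation game is not enough for our purpose. Let the players choose $x,y\in[-1,1]$, let $F(x)=\operatorname{sign}(x)$ and $\eta\in(0,1)$, and consider the payoffs
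\[
u^A=-\tfrac12(x-y)^2,\qquad u^B=-\tfrac12(x-y)^2+\eta\,yF(x).
\]
Put $t=\sqrt{1+\eta^2}-\eta$, so that $t^2+2\eta t=1$. The mediator draws two uniform signs $\sigma,\sigma'$ with correlation $t$, and recommends $x=t\sigma'/2$ and $y=\sigma/2$. Then
\[
\EE[y\mid x]=x,\qquad\EE[x+\eta F(x)\mid y]=(t^2/2+\eta t)\sigma=y .
\]
These are the first order conditions of the two concave problems. We thus have an exact CE, although $F$ never vanishes on its support. The two clusters drift apart and are held in place by the rare event $\sigma\ne\sigma'$.

For small $\eta$, the price is that the players share almost one random bit. Claim~\ref{ClaimSpread} shows that, unless a zero is found, a fixed price of this kind is due in each of the $s$ rounds of a search node.

\appendix

\section{Lossless hashing}\label{SectApp}

\begin{lemma}\label{LemHash}
Let $H$ be uniform in a $(K,\chi)$-lossless family on $\mathbb F_2^L$, where $2\le K\le2^L$.
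\begin{itemize}
\item[a)] Two distinct points have the same image with probability at most $2\chi$.
\item[b)] Let $\nu$ be a measure of mass $m$ with at most $K$ atoms, and let $\dec_H(y)$ be a preimage of $y$ of largest weight. The expected $\nu$-mass of $\{z:\dec_H(Hz)\ne z\}$ is at most $\chi m$.
\item[c)] On a subspace with at most $K$ elements, $H$ is injective with probability at least $1-2\chi$.
\item[d)] Let $\nu$ have mass at most $m$ and atoms at most $m/K$. For $\beta>0$,
\[
\EE\sum_y\nu(H^{-1}y)^{1+\beta}\le(K^{-\beta}+2\chi)\,m^{1+\beta}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
If $S$ is a pair or a subspace on which $H$ is not injective, then $|H(S)|\le|S|/2$. This gives a) and c).

For b), let $S_u=\{z:\nu(z)>u\}$. The mass of the correctly decoded points is
\[
\sum_y\max_{Hz=y}\nu(z)=\int_0^\infty|H(S_u)|\,du,
\]
and its expectation is at least $(1-\chi)\int_0^\infty|S_u|\,du=(1-\chi)m$.

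For d), we may assume that $m=1$ and, after adding mass, that $\nu$ is a probability measure. It is then a mixture of uniform distributions on sets of size $K$. By convexity, it suffices to treat one such set $S$. The points that are alone in their fibre contribute at most $K^{-\beta}$. There are at most $2(K-|H(S)|)$ other points. They contribute at most their mass, whose expectation is at most $2\chi$.
\end{proof}

\end{document}
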